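# An exponential lower bound for the deep inference system KS and its extensions by linear inferences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit DNF tautologies of size $\Theta(n)$ that have polynomial-size Frege proofs but require proofs of size $2^{\Omega(n^{1/3})}$ in KS, the standard cut-free deep inference system for classical logic. This proves the conjecture that KS does not polynomially simulate KS with cocontraction. The bound remains superpolynomial when all linear inferences on $o(n/\log^3 n)$ variables are added as rules. We also prove, with no complexity assumption, that linear inferences have no finite basis. The method reads formulas as electrical networks whose resistances are almost commuting operators.

## 1. Introduction

### 1.1 The systems

Formulas are built from literals, $\top$ and $\bot$ by binary $\wedge$ and $\vee$. The size $|F|$ of a formula is its number of leaves. A deep inference rule $A\to B$ rewrites $C[A]$ to $C[B]$ in any context $C$. A proof is a sequence of such rewrites starting from $\top$, and its size is the sum of the sizes of its lines.

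The system KS of Brünnler and Tiu [BT01] has the following rules, where $a$ is a literal:

- identity $\top\to a\vee\bar a$, weakening $\bot\to a$, and contraction $a\vee a\to a$;
- switch $A\wedge(B\vee C)\to(A\wedge B)\vee C$;
- medial $(A\wedge B)\vee(C\wedge D)\to(A\vee C)\wedge(B\vee D)$;
- associativity, commutativity and unit equations.

We write $\mathrm{KS}^+$ for KS with cocontraction $a\to a\wedge a$. Adding also cut and coweakening gives SKS, which is polynomially equivalent to Frege systems [BG09].

A formula is *linear* if no variable occurs in it twice. A *linear inference* is a valid implication between linear formulas. Let $\mathrm{KS}[k]$ consist of identity, contraction, and all substitution instances of all linear inferences with at most $k$ variables in the premise.

The system $\mathrm{KS}[4]$ polynomially simulates KS. Indeed, weakening, switch, medial and the individual equations are such instances, and a compound equational step splits into polynomially many individual ones [BG09].

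### 1.2 Previous results

KS has polynomial-size proofs of Statman's tautologies [BG09] and of the functional and onto pigeonhole principles [Das15]. In particular, bounded-depth Frege does not simulate it. It also has quasipolynomial proofs of the unrestricted pigeonhole principle [Das14].

Jeřábek [Jer09], building on [AGP02], showed that a Frege proof of size $s$ yields a $\mathrm{KS}^+$ proof of size $s^{O(\log s)}$. Bruscoli, Guglielmi, Gundersen and Parigot gave a direct proof and asked whether the same holds for KS [BGGP16, §8]. It has been conjectured that KS does not polynomially simulate $\mathrm{KS}^+$; see [Das15, §1] and the references there. To our knowledge, no superpolynomial lower bound for KS was known. The recent exponential bounds of [AJ26] concern calculi for linear and affine logics, which lack unrestricted contraction.

Linear inferences underivable from switch and medial were found with 36 variables by Straßburger [Str12] and with 10 by Das [Das13]. Das and Rice [DR23] showed that the minimum is 8. They defined the minimal sets $M_j$ of $j$-variable inferences needed beyond all smaller ones, and computed them for $j\le 9$. Das and Straßburger [DS16] proved that linear inferences have no polynomial-time decidable basis unless $\mathrm{NP}=\mathrm{coNP}$. We know of no earlier unconditional proof that they have no finite basis.

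### 1.3 New results

**Theorem 1.** There are a constant $c>0$ and, for infinitely many $n$, explicit DNF tautologies $T_n$ of size $\Theta(n)$ and bounded width with the following properties.

1. $T_n$ has Frege proofs of size $n^{O(1)}$.
2. For every $k\ge4$, every $\mathrm{KS}[k]$ proof of $T_n$ has size at least $\exp\big(c\,(n/k)^{1/3}\big)$.

In particular, KS proofs of $T_n$ have size $2^{\Omega(n^{1/3})}$.

The bound is superpolynomial for $k=o(n/\log^3n)$. This range is nearly optimal, since $T_n$ has polynomial-size $\mathrm{KS}[k]$ proofs for some $k=O(n)$ (Section 9).

**Corollary 2.**

(a) KS does not simulate Frege, SKS or $\mathrm{KS}^+$, even quasipolynomially.

(b) KS and bounded-depth Frege are incomparable under polynomial simulation.

*Proof.* Part (a) follows from Theorem 1 and the simulations quoted above. For (b), Filmus, Pitassi and Santhanam [FPS15] turn polynomial-size Frege proofs of DNFs into constant-depth proofs of size $2^{O(n^{\delta})}$, for any fixed $\delta>0$. Take $\delta<1/3$. The other direction is in [Das15]. ∎

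Following [DR23], an inference $\varphi\to\psi$ is *derivable with units* from a set of linear inferences if some sequence of linear formulas leads from $\varphi$ to $\psi$ by those rules and by associativity, commutativity and unit laws. The unit laws include $A\wedge\bot=\bot$ and $A\vee\top=\top$.

**Theorem 3.** There is $c>0$ such that, for infinitely many $N$, some linear inference on at most $N$ variables is not derivable with units from all linear inferences on at most $cN/\log^3N$ variables. Hence linear inferences have no finite basis, and infinitely many of the sets $M_j$ are nonempty.

The lower bounds use one deep external result, the existence of the high-dimensional expanders of Kaufman, Kazhdan and Lubotzky [KKL16]. We also treat the three-dimensional grid. It needs no such input and gives the bounds $2^{\Omega(n^{1/9})}$ for KS and $cN^{1/3}/\log^3N$ in Theorem 3.

### 1.4 The idea

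Give each literal a resistance, and read $\wedge$ as series and $\vee$ as parallel composition. With scalar resistances, no negation-free linear inference increases the effective resistance. If $a$ and $\bar a$ have reciprocal resistances, a formula with a short proof therefore has small resistance. This alone is useless, because with scalars every tautology has small resistance.

We use positive operators instead. Our tautologies say that a system of equations on the circle has no approximate solution. The system nevertheless has a "solution" in unitary operators, which commute and satisfy the equations on vectors of low degree. This gives the tautology a large resistance.

The equations also have many continuous symmetries. Continuing these to complex parameters shows that the operator of every small formula, *whatever its depth*, essentially produces only low-degree vectors from the vector of degree zero. So all these operators almost commute, and linear inferences with few variables remain almost sound.

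Several ingredients are classical:

- Parallel sums of operators come from Anderson, Duffin and Trapp [AD69, AT75].
- Our unitaries adapt the sum-of-squares lower bounds of Grigoriev and Schoenebeck [Gri01, Sch08].
- Obtaining decay by analytic continuation of a symmetry is the method of Combes and Thomas [CT73].
- Effective resistances of formulas also appear in quantum query algorithms [JK17].

## 2. The tautologies

### 2.1 Complexes

A *complex* $\Gamma$ is a connected graph, with vertex set $\Gamma_0$ and oriented edge set $\Gamma_1$, together with a set $\Gamma_2$ of oriented simple cycles called *faces*. Put $n=|\Gamma_0|\ge3$. We assume that each vertex lies on at most $d$ edges and each edge on at most $d$ faces, where $d\ge2$. Implicit constants depend only on $d$.

The signed boundary maps $\partial:\mathbb R^{\Gamma_2}\to\mathbb R^{\Gamma_1}$ and $\partial:\mathbb R^{\Gamma_1}\to\mathbb R^{\Gamma_0}$ have entries in $\{0,\pm1\}$ and satisfy $\partial\partial=0$.

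We identify sets with vectors over $\mathbb F_2$. For $W\subseteq\Gamma_0$, the *cut* $\delta W$ is the set of edges with exactly one end in $W$. For $z\subseteq\Gamma_1$, let $\delta z$ be the set of faces containing an odd number of edges of $z$. Then $\delta\delta=0$.

Let $K\ge d(d+2)$. Call $\Gamma$ *$K$-good* if for some $D$ the following hold.

- **(G1)** If $|\delta z|\le2K$, then $\delta z=\delta z'$ for some $z'$ with $|z'|\le D$.
- **(G2)** If $\delta z=0$ and $|z|\le2D+1$, then $z=\delta W$ for some $W$ with $|W|<n/(2(d+2))$.

**Lemma 4.**

(a) There is an explicit infinite family of $K$-good complexes with $d$ constant and $K=\Omega(n)$.

(b) For large $\ell$, the grid $[\ell]^3$ with its unit squares as faces is $\lfloor\ell/100\rfloor$-good, with $d=6$.

*Proof.* (a) Kaufman, Kazhdan and Lubotzky [KKL16, §§1, 4] give an explicit infinite family of connected, bounded-degree, two-dimensional simplicial complexes with bounded cofilling constants and linear cohomological systole over $\mathbb F_2$. As the degree is bounded, their weighted norms are within constant factors of cardinality divided by $n$. So for a constant $h$:

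- every cut $z$ equals $\delta W$ for some $W$ with $|W|\le h|z|$;
- every set $\sigma=\delta z$ equals $\delta z'$ for some $z'$ with $|z'|\le h|\sigma|$;
- every $z$ with $\delta z=0$ and $|z|<n/h$ is a cut.

Take $D=2hK$, with $K$ a small constant multiple of $n$.

(b) Let $\sigma=\delta z$ with $|\sigma|<\ell$. Some horizontal layer contains no square of $\sigma$, so the restriction of $z$ to that planar grid is a cut of it. After adding a cut of $\Gamma$ to $z$, we may assume that $z$ contains no edge of this layer and no vertical edge.

For each remaining edge of $z$, the vertical strip joining it to the layer contains a square of $\sigma$. Each square lies in at most $\ell$ such strips, so $|z|\le\ell|\sigma|$. This proves (G1) with $D=2K\ell$. It also shows that $z$ is a cut whenever $\delta z=0$.

Now let $|W|\le\ell^3/2$. Join each vertex of $W$ to each vertex outside $W$ by correcting the three coordinates in order. Each edge lies on at most $\ell^4/2$ of these paths, so $|W|\le\ell|\delta W|$. Since $\ell(4K\ell+1)<\ell^3/16$, (G2) follows. ∎

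### 2.2 Equations on the circle

Fix a vertex $o$. Take unknowns $x_e,y_f\in\mathbb R/\mathbb Z$ for $e\in\Gamma_1$ and $f\in\Gamma_2$, and consider the equations

$$
2x_e-(\partial y)_e=0\quad(e\in\Gamma_1),\qquad\quad(\partial x)_v=\tfrac12[v=o]\quad(v\in\Gamma_0).
$$

Let $I=\Gamma_1\sqcup\Gamma_2$ and write the unknowns as $(\theta_u)_{u\in I}$. Each equation $c$ has the form $\sum_u\mu^c_u\theta_u=\beta_c$, with integer coefficients and $\sum_u|\mu_u^c|\le d+2$.

Put $\gamma=1/(d+3)$ and $m=(d+2)(d+3)$. Consider a tuple $(j_u)$ of elements of $\{0,\dots,m-1\}$, indexed by the unknowns of an equation $c$. Call it *bad* if $\sum_u\mu^c_uj_u/m$ is at distance more than $\gamma$ from $\beta_c$ in $\mathbb R/\mathbb Z$. Using Boolean variables $p_{u,j}$, define

$$
T_\Gamma\;=\;\bigvee_{u\in I}\ \bigwedge_{j<m}\bar p_{u,j}\ \ \vee\ \ \bigvee_c\ \bigvee_{(j_u)\text{ bad for }c}\ \bigwedge_u p_{u,j_u}.
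$$

This DNF has bounded width and size $\Theta(n)$. We call the terms of the second kind *bad terms*.

**Lemma 5.** $T_\Gamma$ is a tautology and has Frege proofs of size $n^{O(1)}$.

*Proof.* Suppose $T_\Gamma$ is false. For each $u$, let $j$ be least with $p_{u,j}$ true, and set $\theta_u=j/m\in[0,1)$. Every equation then holds modulo 1 with error at most $\gamma$. So there are integers $z_e,w_v$ and reals $\alpha_e,\alpha'_v\in[-\gamma,\gamma]$ with

$$
2x_e-(\partial y)_e=z_e+\alpha_e,\qquad(\partial x)_v=\tfrac12[v=o]+w_v+\alpha'_v.
$$

Since $\partial\partial=0$, we get

$$
(\partial z)_v-[v=o]-2w_v=2\alpha'_v-(\partial\alpha)_v.
$$

The left side is an integer. The right side has absolute value at most $(d+2)\gamma<1$. Hence both vanish, and

$$
\sum_{e\ni v}z_e\equiv[v=o]\pmod2. \tag{1}
$$

Summing over $v$ gives $0\equiv1$, a contradiction.

The parity of $z_e$ is expressed by a formula of constant size. Each instance of (1) follows from the negations of constantly many terms of $T_\Gamma$, so it has a constant-size Frege derivation from them. Together the equations (1) are a substitution instance of a Tseitin contradiction, which has polynomial-size Frege refutations [Urq87]. ∎

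## 3. Removing identity and contraction

A *$k$-step* is an application, in a context, of an instance of a **negation-free** linear inference with at most $k$ variables in its premise. The substituted formulas may contain negative literals.

Every application of a linear rule of $\mathrm{KS}[k]$ is a $k$-step. To see this, suppose a literal $a$ occurs in the premise $\varphi$ of the rule and $\bar a$ in its conclusion $\psi$. Setting $a$ true shows that $\varphi[\top/a]\to\psi[\bot/\bar a]$ is valid. By monotonicity, the rule stays valid when $a$ and $\bar a$ are replaced by two independent variables. Once this is done for all such literals, each variable has only one polarity, and negated variables can be renamed.

**Lemma 6.** Suppose $T$ has a $\mathrm{KS}[k]$ proof of size $S$, where $k\ge4$. Then there is a sequence of at most $S$ $k$-steps, through formulas of size at most $3S$, from a formula $T^-$ to a formula $T^+$, where:

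- $T^-$ is a conjunction of $\top$ and at most $S$ formulas $a\vee\bar a$;
- $T^+$ is obtained from $T$ by replacing each literal occurrence by a disjunction of between 1 and $S$ copies of it.

*Proof.* First postpone all contractions. In each line, represent each literal occurrence by a *block*, meaning a disjunction of copies of that literal. New occurrences get blocks of size one, and linear steps carry blocks along. At a contraction, regard the disjunction of the two old blocks as the new block, so that no rewrite takes place.

Each step adds at most as many leaves as its original conclusion has. So all lines have size at most $S$, and the last line is $T^+$.

Now let $H_1,\dots,H_r$ be the formulas introduced by identity steps, in order. Start from
$$T^-=H_r\wedge(\cdots\wedge(H_1\wedge\top))$$
and carry the unused $H_i$ as a context. Replace the identity step $C[\top]\to C[H_i]$ by a derivation of $C[H_i]$ from $H_i\wedge C[\top]$.

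This derivation moves $H_i$ inwards using $x\wedge(y\circ z)\to(x\wedge y)\circ z$ and $x\wedge(z\circ y)\to z\circ(x\wedge y)$, for $\circ\in\{\wedge,\vee\}$. It ends with $x\wedge\top\to x$. Its length is at most the size of the original line, so there are at most $S$ steps in total. ∎

## 4. The energy of a formula

Let $\mathcal H$ be a complex Hilbert space. Suppose each literal $a$ is assigned a bounded, positive, invertible operator $X_a$. For $v\in\mathcal H$, define $E_F(v)\in[0,\infty]$ by

$$
E_a(v)=\langle v,X_av\rangle,\qquad E_\top(v)=0,\qquad E_\bot(v)=\begin{cases}0&v=0,\\ \infty&v\ne0,\end{cases}
$$

$$
E_{F\wedge G}(v)=E_F(v)+E_G(v),\qquad E_{F\vee G}(v)=\inf_{v_1+v_2=v}\big(E_F(v_1)+E_G(v_2)\big).
$$

Energy is invariant under associativity, commutativity and all unit laws. It is also monotone: if $E_B\le E_A$ pointwise, then $E_{C[B]}\le E_{C[A]}$.

For constant-free formulas, define positive invertible operators by

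$$
X_{F_1\wedge F_2}=X_{F_1}+X_{F_2},\qquad X_{F_1\vee F_2}=\big(X_{F_1}^{-1}+X_{F_2}^{-1}\big)^{-1}.
$$

For $F=F_1\vee F_2$, put $J_i=X_{F_i}^{-1}X_F$. Then $J_1+J_2=1$ and $X_{F_i}J_i=X_F$. For $F=F_1\wedge F_2$, put $J_1=J_2=1$. In both cases, for every bounded operator $Q$,

$$
X_F=\sum_{i=1,2}J_i^*X_{F_i}J_i,\qquad[X_F,Q]=\sum_{i=1,2}J_i^*[X_{F_i},Q]J_i. \tag{2}
$$

For disjunctions, the second identity follows from $[X^{-1},Q]=-X^{-1}[X,Q]X^{-1}$.

By induction, $E_F(v)=\langle v,X_Fv\rangle$. Indeed, at a disjunction the split $v_1=J_1v+w$, $v_2=J_2v-w$ costs
$$\langle v,X_Fv\rangle+\langle w,(X_{F_1}+X_{F_2})w\rangle,$$
so the optimal split is $v_i=J_iv$.

For an occurrence of a subformula $A$ in $F$, define the *transfer operator* $J^F_A$ by $J_F^F=1$, and $J_A^F=J_A^{F_i}J_i$ if $A$ lies in the child $F_i$. The identities (2) iterate: they hold with the sum taken over any family of disjoint subformula occurrences covering all leaves, using their transfer operators.

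Let $F=C[A]$ and $G=C[B]$ be constant-free. Using in $G$ the splits that are optimal for $F$ along the path to the hole gives

$$
E_G(w)-E_F(w)\le E_B(v)-E_A(v),\qquad\text{where } v=J^F_Aw. \tag{3}
$$

## 5. Operators for the literals

Fix a $K$-good complex $\Gamma$ and an integer $N\ge|T_\Gamma|$. Put $R=3\ln N$.

### 5.1 Signed shifts

For $u\in I$ define $g_u\in\mathbb Z^{\Gamma_2}$ as follows. For an edge $e$, let $g_e$ be the vector with $\langle g_e,y\rangle=(\partial y)_e$. For a face $f$, let $g_f$ be twice the unit vector at $f$. Then $\|g_u\|_1\le d$, and

$$
\sum_u\mu^c_ug_u=0\quad\text{for every equation }c. \tag{4}
$$

For edge equations this is the definition of $g_u$. For vertex equations it is $\partial\partial=0$.

Let $\Lambda$ be the group generated by the $g_u$. Take $\mathcal H=\ell^2(\Lambda)$, with orthonormal basis $|q\rangle$. Write
$$\omega=|0\rangle,\qquad E(F)=E_F(\omega).$$
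The *degree* of $q$ is its number of nonzero coordinates.

For $q\in\Lambda$, the reduction $\bar q$ modulo 2 has the form $\delta z$, because $\bar g_e=\delta\{e\}$ and $\bar g_f=0$. Fix a smallest such $z$ and call it $\rho(\bar q)$. Put

$$
z(q,e)=\rho(\bar q)+\{e\}+\rho(\bar q+\bar g_e).
$$

Then $\delta z(q,e)=0$ and $z(q\pm g_e,e)=z(q,e)$.

Let $\chi(z)=-1$ if $z=\delta W$ for some $W$ with $o\in W$ and $|W|<n/2$. Otherwise let $\chi(z)=1$. In a connected graph a cut determines $W$ up to complement, so

$$
\chi(\delta W)=(-1)^{[o\in W]}\quad\text{whenever }|W|<n/2. \tag{5}
$$

Define unitary operators by

$$
U_f^{\pm1}|q\rangle=|q\pm g_f\rangle,\qquad U_e^{\pm1}|q\rangle=\chi(z(q,e))\,|q\pm g_e\rangle.
$$

**Lemma 7.** Let $q$ have degree at most $K$. Then any two of the operators $U_u^{\pm1}$ commute on $|q\rangle$. Moreover, for each equation $c$,
$$\prod_uU_u^{\mu^c_u}|q\rangle=\exp(2\pi i\beta_c)|q\rangle.$$

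*Proof.* Consider any word of length $t\le d+2$ in the $U_u^{\pm1}$ whose shifts sum to zero. Applied to $|q\rangle$, it visits points $q=q_0,\dots,q_t=q$, all of degree at most $K+d(d+2)\le2K$.

By (G1), each set $z(q_r,e)$ met on the way has size at most $2D+1$. By (G2), it equals $\delta W_r$ with $|W_r|<n/(2(d+2))$. The sum $W$ of these sets $W_r$ has size less than $n/2$. By (5), the product of the signs is therefore $\chi(\delta W)$.

The terms $\rho(\bar q_r)$ telescope, since face operators do not change $\bar q$. So $\delta W$ is the set of edges occurring an odd number of times in the word.

By (4), this applies to the word of each equation, as well as to commutator words. For a commutator or an edge equation, $\delta W$ is empty and the sign is $1$. For the equation at a vertex $v$, we have $\delta W=\delta\{v\}$ and the sign is $(-1)^{[v=o]}$. ∎

### 5.2 Resistances

Put

$$
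\kappa_0=\tfrac12\big(\cos\tfrac\pi m+\cos\tfrac{2\pi}m\big),\qquad\kappa=\tfrac12\big(\cos\tfrac\pi m-\cos\tfrac{2\pi}m\big),\qquad h_j(\theta)=\frac{\cos2\pi(\theta-j/m)-\kappa_0}{\kappa}.
$$

Then $h_j\ge1$ within distance $1/(2m)$ of $j/m$, and $h_j\le-1$ at distance at least $1/m$ from $j/m$.

For a unitary $U$, let $h_j(U)$ be the self-adjoint operator obtained by substituting $U$ for $\exp(2\pi i\theta)$. It is a linear combination of $1$, $U$ and $U^{-1}$. Define

$$
L_{p_{u,j}}=-R\,h_j(U_u),\qquad L_{\bar p_{u,j}}=R\,h_j(U_u),\qquad X_a=\exp(L_a).
$$

For literals of any other variable, put $L_a=0$. Since $X_{\bar a}=X_a^{-1}$, we have

$$
E(a\vee\bar a)\le\tfrac12. \tag{6}
$$

Every point of the circle is within $1/(2m)$ of some $j/m$. So, for each $u$,

$$
\sum_jX_{p_{u,j}}^{-1}=\sum_jX_{\bar p_{u,j}}\ge\exp(R)=N^3. \tag{7}
$$

**Lemma 8.** If $G$ is a disjunction of distinct terms of $T_\Gamma$, then $E(G)\ge N^2$.

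*Proof.* We claim that $\langle\omega,X_t^{-1}\omega\rangle\le N^{-3}$ for each term $t$. For terms of the first kind this follows from (7).

Let $t$ be the bad term given by a tuple $(j_u)$ for the equation $c$. Let $\Lambda_c$ be the group generated by the $g_u$ with $u$ occurring in $c$. Its elements have degree at most $d(d+1)\le K$. The subspace $\ell^2(\Lambda_c)$ contains $\omega$ and is invariant under the corresponding $U_u^{\pm1}$.

By Lemma 7, these unitaries commute on this subspace, and every point $(\exp(2\pi i\theta_u))_u$ of their joint spectrum satisfies $c$ exactly. Since the tuple is bad, at each such point some $\theta_u$ is at distance more than $\gamma/(d+2)=1/m$ from $j_u/m$. By the spectral theorem,
$$X_t=\sum_u\exp(-Rh_{j_u}(U_u))\ge N^3$$
on this subspace. This proves the claim.

There are at most $N$ terms, so $\langle\omega,X_G^{-1}\omega\rangle\le N^{-2}$. By Cauchy–Schwarz, $\langle\omega,X_G\omega\rangle\langle\omega,X_G^{-1}\omega\rangle\ge1$. ∎

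## 6. The operators of small formulas almost commute

Set

$$
\eta=\frac{\kappa}{4dR},\qquad\lambda=2\exp(3R/\kappa),\qquad M=N\lambda,\qquad\varepsilon=\exp(-\eta^2K/2).
$$

Call a formula *small* if it is constant-free and has size at most $N$.

### 6.1 Analytic operators

For $s\in\{\pm1\}^{\Gamma_2}$ and real $t$, define the unitary $V_s(t)|q\rangle=\exp(it\langle s,q\rangle)|q\rangle$.

Let $\mathcal A$ be the set of bounded operators $Q$ such that, for every $s$, the map $t\mapsto V_s(t)QV_s(t)^{-1}$ extends to a bounded holomorphic operator-valued function $Q^s(\zeta)$ on the strip $|\operatorname{Im}\zeta|<2\eta$. Put

$$
\|Q\|_*=\sup_{s,\zeta}\|Q^s(\zeta)\|\ \ge\ \|Q\|.
$$

By uniqueness of analytic continuation, each map $Q\mapsto Q^s(\zeta)$ is a unital algebra homomorphism. Uniform limits of holomorphic functions are holomorphic, so $\mathcal A$ is a Banach algebra. If $Q\in\mathcal A$ and the $Q^s(\zeta)$ have uniformly bounded inverses, then $Q^{-1}\in\mathcal A$.

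The shifts $U_u^{\pm1}$ belong to $\mathcal A$, since

$$
U_u^s(\zeta)=\exp(i\zeta\langle s,g_u\rangle)\,U_u. \tag{8}
$$

Let $\Pi$ be the orthogonal projection onto the closed span of the $|q\rangle$ of degree greater than $K$.

**Lemma 9.** For $Q\in\mathcal A$ we have $\|\Pi Q\omega\|\le\varepsilon\|Q\|_*$.

*Proof.* Write $Q\omega=\sum_qv_q|q\rangle$. The $q$-coordinate of $Q^s(\zeta)\omega$ is $\exp(i\zeta\langle s,q\rangle)v_q$ for real $\zeta$, and hence throughout the strip. Take $\zeta=-i\eta$ and average the squared norm over $s$. This gives

$$
\sum_q|v_q|^2\prod_{f\in\Gamma_2}\cosh(2\eta q_f)\le\|Q\|_*^2.
$$

Since $\cosh2\eta\ge1+2\eta^2\ge\exp(\eta^2)$, the product is at least $\varepsilon^{-2}$ whenever $q$ has degree greater than $K$. ∎

For any bounded operator $Q$, define the seminorm

$$
\nu(Q)=\sup\{\|QQ'\omega\|:Q'\in\mathcal A,\ \|Q'\|_*\le1\}\ \le\ \|Q\|.
$$

For bounded $Q_1$ and $Q_2\in\mathcal A$, it satisfies

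$$
\nu(Q_1QQ_2)\le\|Q_1\|\,\nu(Q)\,\|Q_2\|_*. \tag{9}
$$

By Lemma 7, $[L_a,L_b]=[L_a,L_b]\Pi$ for all literals $a,b$. Also $\|L_a\|\le2R/\kappa\le\lambda$. So Lemma 9 gives

$$
\nu([L_a,L_b])\le2\lambda^2\varepsilon\le M^3\varepsilon. \tag{10}
$$

### 6.2 Bounds independent of depth

**Lemma 10.** For each literal $a$ and $0\le t\le1$, we have $\|\exp(tL_a)\|_*\le M$. If $F$ is small, then $X_F^{\pm1}$, $X_F^{\pm1/2}$ and all $J_A^F$ belong to $\mathcal A$, and

$$
\|X_F^{\pm1}\|_*\le M,\qquad\|J^F_A\|_*\le M,\qquad\|X_F^{\pm1/2}\|_*\le M^{1/2}.
$$

Moreover, $\|(X_F^{\pm1}+t)^{-1}\|_*\le(t+1/M)^{-1}$ for all $t\ge0$.

*Proof.* Write $\operatorname{Re}X=(X+X^*)/2$. Recall that if $\operatorname{Re}X\ge b>0$, then $X$ is invertible and $\|X^{-1}\|\le1/b$.

Let $\mathcal S(r)$ be the set of invertible $X$ with $\operatorname{Re}X\ge1/r$ and $\operatorname{Re}X^{-1}\ge1/r$. It is closed under inversion, and its members have norm at most $r$. For invertible $X$,

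$$
\operatorname{Re}X^{-1}\ge1/r\iff X^*X\le r\operatorname{Re}X\iff\|X-r/2\|\le r/2.
$$

The triangle inequality now gives $\mathcal S(r)+\mathcal S(r')\subseteq\mathcal S(r+r')$. So both the sum and the parallel sum of members of $\mathcal S(r)$ and $\mathcal S(r')$ lie in $\mathcal S(r+r')$.

*Literals.* By (8), $L_a^s(\zeta)$ is either zero or the function

$$
\theta\mapsto\pm\frac R\kappa\Big(\cos\big(2\pi(\theta-j/m)+\zeta\langle s,g_u\rangle\big)-\kappa_0\Big)
$$

applied to the unitary $U_u$. The imaginary part $\tau$ of the argument of the cosine satisfies $|\tau|\le2\eta d=\kappa/(2R)\le1$. Use $|\sinh\tau|\le2|\tau|$ and $\cosh\tau\le2$. The values of the function then have imaginary part in $[-1,1]$ and real part in $[-3R/\kappa,3R/\kappa]$.

This proves the bound on $\exp(tL_a)$. Since $\cos1>1/2$, it also shows that $X_a^s(\zeta)\in\mathcal S(\lambda)$.

*Formulas.* By induction, $X_F^{\pm1}\in\mathcal A$ and
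$$X_F^s(\zeta)\in\mathcal S(|F|\lambda)\subseteq\mathcal S(M).$$
This gives the bounds on $X_F^{\pm1}$ and $(X_F^{\pm1}+t)^{-1}$.

*Transfer operators.* The first identity in (2) does not use self-adjointness, so it holds for the values at each $(s,\zeta)$. Iterate it and take real parts. With $J=(J_A^F)^s(\zeta)$, we obtain

$$
M^{-1}J^*J\le J^*\big(\operatorname{Re}X_A^s(\zeta)\big)J\le\operatorname{Re}X_F^s(\zeta)\le M.
$$

Hence $\|J\|\le M$.

*Square roots.* For $Z=X_F^{\pm1}$, use

$$
Z^{-1/2}=\frac1\pi\int_0^\infty t^{-1/2}(Z+t)^{-1}\,dt. \tag{11}
$$

The integral converges in $\mathcal A$, with norm at most $\frac1\pi\int_0^\infty t^{-1/2}(t+1/M)^{-1}dt=M^{1/2}$. ∎

**Lemma 11.** If $Y=X_F^{\pm1/2}$ and $Y'=X_G^{\pm1/2}$ with $F,G$ small, then $\nu([Y,Y'])\le M^{21}\varepsilon$.

*Proof.* Let $Q$ be bounded. We apply (9) and Lemma 10 to four identities.

1. From $[X_a,Q]=\int_0^1\exp((1-t)L_a)\,[L_a,Q]\,\exp(tL_a)\,dt$, we get $\nu([X_a,Q])\le M^2\nu([L_a,Q])$.

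2. Iterating (2) down to the at most $N$ leaves gives $\nu([X_F,Q])\le M^3\max_a\nu([X_a,Q])$.

3. From $[X^{-1},Q]=-X^{-1}[X,Q]X^{-1}$, we get $\nu([X_F^{-1},Q])\le M^2\nu([X_F,Q])$.

4. For $Z=X_F^{\pm1}$, the same identity inside (11) gives
$$
\nu([Z^{-1/2},Q])\le\frac{\nu([Z,Q])}\pi\int_0^\infty\frac{t^{-1/2}\,dt}{(t+1/M)^2}\le M^2\nu([Z,Q]).
$$

Together these give $\nu([Y,Q])\le M^9\max_a\nu([L_a,Q])$, and the same holds for $Y'$. Hence
$$\nu([Y,Y'])\le M^{18}\max_{a,b}\nu([L_a,L_b]).$$
Now apply (10). ∎

A product of commuting positive operators is positive. We need the following approximate version.

**Lemma 12.** Let each of $Z_1,\dots,Z_r$ have the form $X_F^{\pm1}$ for some small $F$. Let $v=J\omega$ with $\|J\|_*\le M$. Then

$$
\operatorname{Re}\langle v,Z_1\cdots Z_rv\rangle\ge-M^{3r+22}\varepsilon.
$$

*Proof.* Put $Y_i=Z_i^{1/2}$. At most $2r^2\le M^{2r}$ swaps of adjacent factors turn $Q=Y_1Y_1\cdots Y_rY_r$ into the positive operator $Q'=Y_1\cdots Y_rY_r\cdots Y_1$.

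By (9) and Lemmas 10 and 11, each swap changes the product by at most $M^{r-1}M^{21}\varepsilon$ in the seminorm $\nu$. So $\nu(Q-Q')\le M^{3r+20}\varepsilon$. Finally,
$$|\langle v,(Q-Q')v\rangle|\le\|v\|\,\nu(Q-Q')\,\|J\|_*\le M^2\nu(Q-Q').\qquad∎$$

## 7. Linear inferences barely increase energy

**Proposition 13.** There is a constant $C_0$, depending only on $d$, with the following property. Suppose $k\ge1$ and $K\ge C_0k\ln^3N$. If $F\to G$ is a $k$-step and each of $F,G$ has at most $N$ literal occurrences, then

$$
E(G)\le E(F)+N^{-5}.
$$

*Proof.* We prove that $E(G)\le E(F)+M^{40k}\varepsilon$. This suffices, because $\ln M=O(\ln N)$ and $\ln(1/\varepsilon)=\Omega(K/\ln^2N)$.

Write $F=C[A]$ and $G=C[B]$. Here $A\to B$ arises from a negation-free linear inference $\varphi\to\psi$ by substituting a formula $A_x$ for each variable $x$.

*Removing constants.* The unit laws reduce every formula to $\top$, to $\bot$, or to a constant-free formula. Treat the literals as independent variables. Then a formula reduces to $\top$ exactly when it is true with all literals false, and to $\bot$ exactly when it is false with all literals true. The implication $A\to B$ is valid under this reading.

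If $A$ reduces to $\bot$ or $B$ to $\top$, then $E_B\le E_A$ and we are done. Otherwise, by validity, neither reduces to a constant. Reduce the $A_x$, absorb those that become constants into $\varphi$ and $\psi$, and then reduce $\varphi$, $\psi$ and $C$.

If the hole of $C$ disappears, then $E(F)=E(G)$. If not, we have a constant-free $k$-step with the same energies. So assume that everything is constant-free.

Put $v=J_A^F\omega$. By (3), it suffices to bound $E_B(v)-E_A(v)$.

*Minterms.* The only minterm of a variable $x$ is $\{x\}$. The minterms of a disjunction are those of its two children. The minterms of a conjunction are the unions of one minterm from each child. A formula is true exactly when all variables of some minterm are true.

The formula $\varphi$ has at most $2^k$ minterms. By validity, each minterm $P$ of $\varphi$ contains a minterm $\widehat P$ of $\psi$. Fix one for each $P$.

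*Decomposing the current in $A$.* For a subformula $\xi$ of $\varphi$, write $X_\xi$ for the operator of its substitution instance. Define operators $\pi_P^\xi$, for the minterms $P$ of $\xi$, recursively:

- for a variable, $\pi^x_{\{x\}}=1$;
- if $\xi=\xi_1\vee\xi_2$ and $P$ is a minterm of $\xi_i$, then $\pi_P^\xi=\pi_P^{\xi_i}X_{\xi_i}^{-1}X_\xi$;
- if $\xi=\xi_1\wedge\xi_2$, then $\pi^\xi_{P_1\cup P_2}=\pi^{\xi_1}_{P_1}\pi^{\xi_2}_{P_2}$.

Put $\pi_P=\pi_P^\varphi$. A simultaneous induction, which uses no commutativity, gives

$$
\sum_P\pi_P=1,\qquad\sum_{P\ni x}\pi_P=J^A_{A_x}.
$$

Put $v_P=\pi_Pv$, so that $\sum_Pv_P=v$. By (2),

$$
E_A(v)=\sum_x\ \sum_{P,P':\ x\in P\cap P'}\operatorname{Re}\langle v_P,X_{A_x}v_{P'}\rangle. \tag{12}
$$

*Rerouting it through $B$.* For any vectors $w_O$ indexed by the minterms $O$ of $\psi$,

$$
E_B\Big(\sum_Ow_O\Big)\le\sum_xE_{A_x}\Big(\sum_{O\ni x}w_O\Big).
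$$

This follows by induction on $\psi$. At a disjunction, split the sum according to the child containing $O$. At a conjunction, for each child, group the vectors according to the part of $O$ in that child.

Apply this with $w_O=\sum_{P:\,\widehat P=O}v_P$ to obtain

$$
E_B(v)\le\sum_x\ \sum_{P,P':\ x\in\widehat P\cap\widehat{P'}}\operatorname{Re}\langle v_P,X_{A_x}v_{P'}\rangle. \tag{13}
$$

*Comparing the sums.* Since $\widehat P\subseteq P$, the sum in (13) is obtained from (12) by deleting at most $k4^k\le M^{3k}$ terms. Each deleted term equals
$$\operatorname{Re}\langle v,\pi_P^*X_{A_x}\pi_{P'}v\rangle.$$

The formula $\varphi$ has at most $k-1$ disjunctions. So the operator here is a product of at most $4k$ factors of the kind allowed in Lemma 12. By Lemmas 10 and 12, each deleted term is at least $-M^{12k+22}\varepsilon$. Therefore
$$E_B(v)-E_A(v)\le M^{15k+22}\varepsilon\le M^{40k}\varepsilon.\qquad∎$$

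## 8. Proofs of the theorems

### Proof of Theorem 1

Let $\Gamma$ be $K$-good, and suppose $T=T_\Gamma$ has a $\mathrm{KS}[k]$ proof of size $S$. Put $N=3S$ and use the operators of Section 5. Take the derivation from $T^-$ to $T^+$ given by Lemma 6.

By (6), $E(T^-)\le S/2$.

A block of $r\le S$ copies of $a$ has operator $X_a/r\ge X_a/S$. Energy is monotone and homogeneous in the energies of the leaves. So Lemma 8 gives

$$
E(T^+)\ge E(T)/S\ge N^2/S=9S.
$$

If $K\ge C_0k\ln^3N$, then Proposition 13 gives $E(T^+)\le S/2+SN^{-5}$, a contradiction. Hence $K<C_0k\ln^3(3S)$. Since $S\ge3$, we have $3S\le S^2$, and therefore

$$
S\ge\exp\Big(\tfrac12\big(K/(C_0k)\big)^{1/3}\Big).
$$

Lemma 4(a) provides complexes with $K=\Omega(n)$, and Lemma 5 provides the Frege proofs. The bound for KS follows because $\mathrm{KS}[4]$ polynomially simulates KS. ∎

### Proof of Theorem 3

We use standard facts about constant-free, negation-free linear formulas; see [DS16]. The *web* of such a formula is the graph joining two variables when their least common connective is $\wedge$. The minterms are the maximal cliques of the web. The *maxterms* are the minimal sets of variables whose falsity makes the formula false. A minterm and a maxterm meet in exactly one variable. Two such formulas compute the same function exactly when they are equal modulo associativity and commutativity.

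The next lemma is the length bound of Das and Straßburger [DS16, Theorem 5.9]. We include their argument.

**Lemma 14.** Let $f_0<\dots<f_l$ be Boolean functions computed by such formulas on the same set of at most $N$ variables. Suppose that for each variable $x$ there is an assignment $\alpha_x$ to the others with $f_0(\alpha_x,1)=1$ and $f_l(\alpha_x,0)=0$. Then $l\le N^4$.

*Proof.* For each $x$, choose a maxterm $O_l^x$ of $f_l$ that is false under $(\alpha_x,0)$. Going backwards, choose maxterms $O_i^x\subseteq O_{i+1}^x$ of $f_i$. All of them contain $x$, because $f_i(\alpha_x,1)=1$.

Suppose some minterm $P$ of $f_i$ strictly contains a minterm $P'$ of $f_{i+1}$. Pick $x\in P\setminus P'$. Then $O_i^x\cap P=\{x\}$, while $O^x_{i+1}$ meets $P'$. So $O_i^x\subsetneq O_{i+1}^x$. There are at most $N(N-1)$ steps of this kind.

At any other step, every minterm of $f_i$ is a minterm of $f_{i+1}$, so the web strictly grows. At most $\binom N2$ such steps occur consecutively. ∎

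Take $\Gamma$ from Lemma 4(a), and put $N=|T_\Gamma|$, so that $K=\Omega(N)$. For each bad term $t$ and each $p_{u,j}$ in $t$, introduce a new variable $w_{t,u}$. Define

$$
\Phi=\bigwedge_{u\in I}\ \bigvee_{j<m}\ \bigwedge_{t\ni p_{u,j}}w_{t,u},\qquad\quad\Psi=\bigvee_{t\text{ bad}}\ \bigwedge_uw_{t,u}.
$$

Both formulas are linear and have at most $N$ variables. The implication $\Phi\to\Psi$ is valid, because by Lemma 5 every choice of one $j$ for each $u$ contains a bad tuple.

Give $w_{t,u}$ the operator of the variable $p_{u,j}$ that it stands for. By (7), each conjunct of $\Phi$ has energy at most $N\cdot N^{-3}$, so $E(\Phi)\le1$. By Lemma 8, $E(\Psi)\ge N^2$.

As in [Das13], we pass to a nontrivial inference. Start with $(\varphi,\psi)=(\Phi,\Psi)$. While $\varphi[\top/x]\to\psi[\bot/x]$ is valid for some remaining variable $x$, make this replacement. By monotonicity of energy, the final inference $\varphi\to\psi$ still satisfies

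$$
E(\varphi)\le1,\qquad E(\psi)\ge N^2. \tag{14}
$$

At least one variable remains, since no valid implication between constants satisfies (14). For each remaining $x$, there is an assignment $\alpha_x$ with $\varphi(\alpha_x,1)=1$ and $\psi(\alpha_x,0)=0$.

Suppose $\varphi\to\psi$ is derivable with units from linear inferences on at most $k=\lfloor K/(C_0\ln^3N)\rfloor$ variables. Regard the rule applications as $k$-steps. Replace by $\bot$ every literal other than the unnegated remaining variables. This preserves $k$-steps and equations.

Every line is now a negation-free linear formula with at most $N$ literals, and it lies between $\varphi$ and $\psi$. The assignments $\alpha_x$ show that it depends on every remaining variable.

A step that preserves the Boolean function preserves the energy, because the two reduced formulas are equal modulo associativity and commutativity. By Lemma 14, at most $N^4$ steps change the function. Each of these is a $k$-step, so Proposition 13 gives
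$$E(\psi)\le1+N^4N^{-5}\le2.$$
This contradicts (14), and proves the first assertion.

Since $k\to\infty$, no finite set of linear inferences derives all of them. The finite sets $M_j$ together derive all linear inferences [DR23], so infinitely many of them are nonempty. ∎

## 9. Concluding remarks

**The range of $k$.** For each $u$, the formula

$$
G_u=\bigwedge_j\bar p_{u,j}\ \vee\ \bigvee_j\ \bigwedge_{t\ni p_{u,j}}p_{u,j}
$$

is a tautology of constant size, so it has a constant-size KS proof. Since $\Phi\to\Psi$ is valid, $\bigwedge_uG_u\to T_\Gamma$ is an instance of a single linear inference on $|T_\Gamma|$ variables. Thus $T_\Gamma$ has polynomial-size $\mathrm{KS}[k]$ proofs for $k=|T_\Gamma|=O(n)$. Up to constant factors, the least $k$ that makes $T_n$ easy lies between $n/\log^3n$ and $n$.

**What remains open.** Cocontraction doubles a resistance, so the argument does not apply to $\mathrm{KS}^+$. It does not decide whether $\mathrm{KS}^+$ polynomially simulates Frege, or whether KS polynomially simulates dag-like resolution. We do not claim that the exponent $1/3$ is optimal.

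## References

- [AD69] W. N. Anderson, R. J. Duffin. Series and parallel addition of matrices. *J. Math. Anal. Appl.* 26, 1969.
- [AGP02] A. Atserias, N. Galesi, P. Pudlák. Monotone simulations of non-monotone proofs. *J. Comput. Syst. Sci.* 65, 2002.
- [AJ26] A. Akbar Tabatabai, R. Jalali. Proof complexity of linear logics. arXiv:2601.22393, 2026.
- [AT75] W. N. Anderson, G. E. Trapp. Shorted operators II. *SIAM J. Appl. Math.* 28, 1975.
- [BG09] P. Bruscoli, A. Guglielmi. On the proof complexity of deep inference. *ACM Trans. Comput. Log.* 10(2), 2009.
- [BGGP16] P. Bruscoli, A. Guglielmi, T. Gundersen, M. Parigot. Quasipolynomial normalisation in deep inference via atomic flows and threshold formulae. *Log. Methods Comput. Sci.* 12, 2016.
- [BT01] K. Brünnler, A. Tiu. A local system for classical logic. *LPAR* 2001.
- [CT73] J.-M. Combes, L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* 34, 1973.
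- [Das13] A. Das. Rewriting with linear inferences in propositional logic. *RTA* 2013.
- [Das14] A. Das. On the pigeonhole and related principles in deep inference and monotone systems. *CSL-LICS* 2014.
- [Das15] A. Das. On the relative proof complexity of deep inference via atomic flows. *Log. Methods Comput. Sci.* 11(1), 2015.
- [DR23] A. Das, A. Rice. Enumerating independent linear inferences. *Log. Methods Comput. Sci.* 19(2), 2023.
- [DS16] A. Das, L. Straßburger. On linear rewriting systems for Boolean logic and some applications to proof theory. *Log. Methods Comput. Sci.* 12(4), 2016. arXiv:1610.08772.
- [FPS15] Y. Filmus, T. Pitassi, R. Santhanam. Exponential lower bounds for AC⁰-Frege imply superpolynomial Frege lower bounds. *ACM Trans. Comput. Theory* 7(2), 2015.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theoret. Comput. Sci.* 259, 2001.
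- [Jer09] E. Jeřábek. Proof complexity of the cut-free calculus of structures. *J. Logic Comput.* 19, 2009.
- [JK17] S. Jeffery, S. Kimmel. Quantum algorithms for graph connectivity and formula evaluation. *Quantum* 1, 2017.
- [KKL16] T. Kaufman, D. Kazhdan, A. Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. *Geom. Funct. Anal.* 26, 2016. arXiv:1409.1397.
- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain k-CSPs. *FOCS* 2008.
- [Str12] L. Straßburger. Extension without cut. *Ann. Pure Appl. Logic* 163, 2012.
- [Urq87] A. Urquhart. Hard examples for resolution. *J. ACM* 34, 1987.
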